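\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tw}{Tw}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Monodromy of real plane curves]{Monodromy and vanishing cycles for positive and hyperbolic real plane curves}
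\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the mapping class group monodromy of two classical families of real plane curves: curves without real points, in every even degree $d\ge 8$, and hyperbolic curves, in every degree $d\ge 7$. In the first case the monodromy acts on a non-orientable surface. It consists of the products of Dehn twists that preserve a $(d-3)$-spin structure and the Guillou--Marin quadratic form. This identifies the curves that can be pinched in a degeneration through positive forms, and gives a real analogue of Beauville's theorem on homological monodromy. The main tool is a generation theorem for spin mapping class groups of non-orientable surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $f\in\R[x,y,z]$ be a form of degree $d$ whose zero locus $C_f\subset\CP^2$ is smooth. Complex conjugation $\sigma$ acts on $C_f$, and the quotient $N_f=C_f/\sigma$ is a compact surface. The space of all such forms falls into chambers, which give the rigid isotopy classes of real plane curves. Over each chamber the surfaces $N_f$ form a bundle, and the \emph{real monodromy problem} asks for the image of the fundamental group of the chamber in the mapping class group of the fiber.

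We solve this problem for positive forms and for hyperbolic forms. For $d$ even, put
\[
\cP_d=\{f \mid f>0\text{ on }\R^3\setminus\{0\},\ C_f\text{ is smooth}\}.
\]
This space is connected, and it parametrizes all smooth curves of degree $d$ without real points. Fix a base point, with curve $C$ of genus $g=(d-1)(d-2)/2$. The quotient $N$ is a closed non-orientable surface with $g+1$ crosscaps. We write $\Gamma_d\le\Mod(N)$ for the monodromy group of $\cP_d$.

Three structures enter the answer. The first is the subgroup $\Tw(N)$ generated by Dehn twists, which has index two in $\Mod(N)$. The second is the $(d-3)$-spin structure $\phi$ on $C$ given by $K_C\cong\mathcal O(1)^{\otimes(d-3)}$. Mapping classes of $N$ act on such structures through their orientation-preserving lifts to $C$. The third comes from the embedding of $N$ in $\CP^2/\sigma\cong S^4$: it is the Guillou--Marin quadratic form $q\colon H_1(N;\Z/2)\to\Z/4$.

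\begin{maintheorem}\label{thm:A}
Let $d\ge8$ be even. A mapping class of $N$ is the monodromy of a loop in $\cP_d$ if and only if it is a product of Dehn twists and preserves both $q$ and $\phi$. In symbols,
\[
\Gamma_d=\Tw(N)[q,\phi].
\]
In particular, $\Gamma_d$ has finite index in $\Mod(N)$.
\end{maintheorem}

For any $d$, let $\cH_d$ be the space of real forms $f$, monic in $z$, such that $C_f$ is smooth and $f(x,y,\cdot)$ has $d$ distinct real roots for each real $(x,y)\ne(0,0)$. These are the smooth \emph{hyperbolic} forms. The real points of $C_f$ make up a maximal nest, which cuts $C_f$ into two halves. So $N_f$ can be identified with the half $F$ on which $|x-iy|\le|x+iy|$. Ordering the real roots parametrizes $\partial F$, and hence the monodromy takes values in the group $\Mod(F)$ of mapping classes fixing $\partial F$ pointwise. Let $\xi$ be the framing of $F$ by the Hamiltonian vector field of $f$ in the affine chart $x+iy=1$.

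\begin{maintheorem}\label{thm:B}
For $d\ge7$, the monodromy group of $\cH_d$ is the framed mapping class group $\Mod(F)[\xi]$.
\end{maintheorem}

Theorem~\ref{thm:B} is much the easier of the two. Its proof is essentially the first step in the proof of Theorem~\ref{thm:A}.

\begin{remark}[A purely real invariant]
For even $d$, the homological monodromy of complex plane curves is the whole symplectic group \cite{Be}, so it fixes no theta characteristic when $d\ge4$. On the other hand, $q$ determines a theta characteristic on $C$ (Section~\ref{ss:structures}). Thus $\Gamma_d$ is not obtained by taking the complex monodromies that commute with $\sigma$.
\end{remark}

\begin{remark}[The degree bounds]
The bounds on $d$ come from the genus hypotheses in the theory of framed mapping class groups. We make no claim in lower degrees.
\end{remark}

\para{Corollary: vanishing cycles}
Consider a path of positive forms that starts at the base point and stays in $\cP_d$ until its endpoint, where the only singularities are two conjugate nodes. It collapses a simple closed curve of $N$, which we call a \emph{vanishing cycle}. A simple closed curve $a\subset N$ is \emph{admissible} if it is two-sided, $N\setminus a$ is connected and non-orientable, $q(a)=2$, and the lifts of $a$ to $C$ have $\phi$-winding number zero.

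\begin{corollary}
For even $d\ge8$, the vanishing cycles on $N$ are exactly the admissible curves.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:upper}, vanishing cycles are admissible and their twists generate $\Gamma_d$. So they form a nonempty $\Gamma_d$-invariant set of admissible curves. By Theorems~\ref{thm:A} and~\ref{thm:C}, $\Gamma_d$ is transitive on admissible curves.
\end{proof}

\para{Corollary: homological monodromy}
The action on homology does not see $\phi$.

\begin{corollary}
For even $d\ge8$, an automorphism of $H_1(N;\Z)$ is induced by a loop in $\cP_d$ if and only if it preserves $q$ and has determinant $1$ on $H_1(N;\R)$. In particular, the monodromy acts on $H_1(N;\Z)/\mathrm{torsion}$ as a subgroup of finite index in $\mathrm{SL}_g(\Z)$.
\end{corollary}
\begin{proof}
Every automorphism preserving the mod $2$ intersection form is induced by a mapping class \cite{GP}, and $\Tw(N)$ is the kernel of the determinant. So the group in the statement is the image of $\Tw(N)[q]$. By Propositions~\ref{prop:odd} and~\ref{prop:two}, each element of $\Tw(N)[q]$ is an element of $\Tw(N)[q,\phi]=\Gamma_d$ times a product of bounding pair maps. The latter act trivially on homology.
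\end{proof}

\para{Previous work}
Over $\C$ the monodromy problem is well understood. Beauville \cite{Be} determined the action on homology for plane curves. The mapping class group monodromy was studied on toric surfaces by Cr\'etois--Lang \cite{CL} and Salter \cite{Sa}. Banerjee--Salter determined it for complete intersections \cite{BS1} and for sufficiently ample curves on simply connected surfaces \cite{BS2}. We use two theorems from this circle of ideas: the generation theorem of Calderon--Salter \cite{CS} for framed mapping class groups, and the description by Portilla Cuadrado--Salter \cite{PS} of the monodromy of a plane curve singularity.

Over $\R$, the results we know concern low degrees; see \cite{DK} for background. Itenberg \cite{It}, extending work of Kharlamov, found the permutations of ovals realized in each chamber of sextics. Heckman--Rieken \cite{HR} studied the moduli of real quartics through their periods. To our knowledge, neither the monodromy groups above nor their actions on homology were known in any of the degrees treated here.

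On the topological side, the closest result is due to Hirose \cite{Hi}. He combined theorems of Szepietowski and Nowik to find generators for the stabilizer of one particular form $q$, and Section~\ref{ss:two} follows that strategy. His generators include crosscap slides, which never occur in $\Gamma_d$. We need generation by admissible twists, for arbitrary $q$ and in the presence of $\phi$.

\para{Overview I: the geometry}
Let $d=2k$. A union of $k$ concentric imaginary circles has just two singular points, which are conjugate. For a nearby smooth curve, $N$ is the Milnor fiber $F$ of one of these points with a M\"obius band attached to each of its $k$ boundary components. Real perturbations realize the whole monodromy group of the singularity, so $\Gamma_d$ contains the framed mapping class group of $F$.

To leave $F$, we deform two of the conics until they are tangent at a new pair of points. The resulting tacnodes give a Dehn twist about a \emph{bridge}, a curve that crosses two of the M\"obius bands once each. The use of tacnodes to obtain vanishing cycles running through two components of a reducible curve is a technique of \cite{BS1,BS2}.

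\para{Overview II: the group theory}
Theorem~\ref{thm:C} says that the framed mapping class group of $F$ and the twists about $k-1$ bridges generate $\Tw(N)[q,\phi]$. A bridge meets $F$ in two arcs, and the framed mapping class group preserves the winding number of each. The key step (Lemma~\ref{lem:transfer}) moves winding number from one arc to the other. It takes place in an orientable subsurface whose orientation agrees with that of $F$ along one arc and disagrees along the other. Comparing different choices of $F\subset N$ then yields all admissible twists. A separate argument shows that these generate $\Tw(N)[q,\phi]$.

\para{Organization}
Section~\ref{s:framed} collects what we need about orientable surfaces. Section~\ref{s:nonor} sets up the non-orientable theory and states Theorem~\ref{thm:C}, which is proved in Sections~\ref{s:twists} and~\ref{s:subgroup}. Section~\ref{s:geometry} constructs the monodromy elements, and Section~\ref{s:proof} proves Theorems~\ref{thm:A} and~\ref{thm:B}.

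\section{Framed mapping class groups}\label{s:framed}

In this section $S$ is a compact connected oriented surface. In Sections~\ref{s:framed}--\ref{s:subgroup}, curves are simple and closed, and arcs are embedded.

\subsection{Winding numbers}
For $r\ge0$, an \emph{$r$-spin structure} on $S$ is a class $\theta\in H^1(UTS;\Z/r)$ with value $1$ on the oriented fiber of the unit tangent bundle. When $r=0$ it is a \emph{framing}. The \emph{winding number} $\theta(c)$ of an oriented curve is the value of $\theta$ on its tangent lift. If $x,x'$ are oriented curves, or oriented proper arcs that agree near their ends, we write $\theta(x'-x)$ for the value of $\theta$ on the difference of their tangent lifts. A curve on $S$ is \emph{admissible} if it is nonseparating and has winding number zero.

We use two standard properties \cite[Section 2.1]{CS}. The first is $\theta(T_cx-x)=\pair{x,c}\theta(c)$. The second is that the winding numbers of the oriented boundary components of a subsurface add up to its Euler characteristic. Also, if $r$ is even, there is a quadratic refinement $Q_\theta\colon H_1(S;\Z/2)\to\Z/2$ of the intersection form with $Q_\theta(c)=\theta(c)+1$ on curves \cite{Jo}.

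For the rest of the section assume $\partial S\neq\emptyset$, so that every $r$-spin structure lifts to a framing. For $f\in\Mod(S)$ define $\delta_\theta(f)\in H_1(S;\Z/r)$ by
\[
\pair{x,\delta_\theta(f)}=\theta(fx-x)\qquad\text{for all curves and proper arcs }x.
\]
This class exists because Dehn twists generate $\Mod(S)$ and
\begin{equation}\label{eq:delta}
\delta_\theta(T_c)=\theta(c)[c],\qquad \delta_\theta(ff')=\delta_\theta(f)+\delta_{f^*\theta}(f').
\end{equation}
We write $\Mod(S)[\theta]$ for the subgroup on which $\delta_\theta$ vanishes. For a framing this is the \emph{framed mapping class group}. We have $\delta_\theta(f)=\delta_\theta(f')$ if and only if $f\in\Mod(S)[\theta]\,f'$. The map $\delta$ is natural under inclusions of surfaces. It is unchanged if we reverse the orientation of $S$ and replace $\theta$ by $-\theta$.

\subsection{Change of coordinates}
The two lemmas below are versions of known facts \cite{RW,CS}. We include proofs in order to have them in exactly the form required. Let $B(S)$ be the group generated by the \emph{bounding pair maps} $T_{c'}T_c^{-1}$, where $c$ is nonseparating and $c\cup c'$ is the boundary of a subsurface of genus one.

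\begin{lemma}\label{lem:BP}
Suppose $S$ has genus at least $2$. There is a surjective homomorphism $\delta\colon B(S)\to 2H_1(S;\Z)$ whose reduction mod $r$ equals $\delta_\theta$ for every $r$-spin structure $\theta$.
\end{lemma}
\begin{proof}
Every nonseparating curve $c$ belongs to such a pair, with the genus one subsurface on either chosen side of $c$. Orient $c'$ to be homologous to $c$. Then $\theta(c')-\theta(c)=\pm2$, with the sign determined by the side. So $\delta_\theta(T_{c'}T_c^{-1})=\pm2[c]$ for all $\theta$. Now use \eqref{eq:delta} and the fact that nonseparating curves generate $H_1(S;\Z)$.
\end{proof}

\begin{lemma}\label{lem:coords}
Suppose $S$ has genus at least $2$ and $r\ge0$ is even.
\begin{enumerate}
\item The image of $\delta_\theta$ is $\{v\in H_1(S;\Z/r)\mid Q_\theta(v)=0\}$.
\item Let $X$ be a union of disjoint curves and proper arcs such that $S\setminus X$ is connected of genus at least $2$. If $f\in\Mod(S)$ satisfies $\theta(fx-x)=0$ for each component $x$ of $X$, then some element of $\Mod(S)[\theta]$ agrees with $f$ on $X$.
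\item Let $x_1,\dots,x_p$ be curves and proper arcs that are part of a basis of $H_1(S,\partial S;\Z)$ and are disjoint from some one-holed torus. Then $\theta(fx_1-x_1),\dots,\theta(fx_p-x_p)$ take arbitrary prescribed values for suitable $f\in\Mod(S)$. This applies in particular to a single nonseparating curve or arc.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $v=\delta_\theta(f)$, then $Q_\theta(v+v')=Q_\theta(v)+Q_{f^*\theta}(v')$ for all $v'$. Since $Q_\theta(\theta(c)[c])=0$, the formulas \eqref{eq:delta} show that $Q_\theta$ vanishes on the image.

For the converse it is enough, by Lemma~\ref{lem:BP}, to work mod $2$. Let $Q_\theta(v)=0$. If $v$ is outside the radical of the intersection form, it is the class of a nonseparating curve $c$. Then $\theta(c)$ is odd and $\delta_\theta(T_c)=v$. If $v$ is in the radical, first realize a class $v_1$ outside the radical with $Q_\theta(v_1)=0$, say by $f$. Then apply the previous case to $v+v_1$ and $f^*\theta$.

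(2) The class $\delta_\theta(f)$ pairs to zero with each component of $X$, so it comes from $H_1(S\setminus X;\Z/r)$. By (1) it equals $\delta_\theta(f')$ for some $f'$ supported in $S\setminus X$. Take $ff'^{-1}$.

(3) Choose $v$ having the prescribed pairings with the $x_i$. The homology of the torus is an orthogonal summand of $H_1(S)$ on which $Q_\theta$ takes both values. Change the component of $v$ in this summand so that $Q_\theta(v)=0$, and apply (1).
\end{proof}

\subsection{Generating sets}

\begin{theorem}[{Calderon--Salter \cite[Theorem B(II)]{CS}}]\label{thm:CS}
Let $\xi$ be a framing of $S$, and let $c_1,\dots,c_\ell$ be admissible curves. Suppose that $c_1,\dots,c_p$ pairwise meet at most once, that their intersection graph is a tree containing $E_6$, and that their regular neighborhood $S_p$ has genus at least $5$. Suppose that for $j>p$ the curve $c_j$ meets $S_{j-1}$ in one arc, and let $S_j$ be obtained from $S_{j-1}$ by attaching a $1$-handle along the rest of $c_j$. If $S_\ell=S$, then the twists $T_{c_j}$ generate $\Mod(S)[\xi]$.
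\end{theorem}

\begin{proposition}\label{prop:gen}
Let $S$ have genus at least $6$, and let $\theta$ be an $r$-spin structure with $r\ge0$ even.
\begin{enumerate}
\item $\Mod(S)[\theta]$ is generated by twists about admissible curves, and $H_1(S;\Z)$ has a basis of admissible curves.
\item Let the oriented surface $S^+$ be obtained by attaching a $1$-handle to $S$, and let $\theta$ be extended to $S^+$. If $a\subset S^+$ is admissible and runs once over the handle, then $\Mod(S)[\theta]$ and $T_a$ generate $\Mod(S^+)[\theta]$.
\item Let $\xi$ be a framing lifting $\theta$, and let $c$ be nonseparating with $\xi(c)=r$. Then $\Mod(S)[\xi]$ and $T_c$ generate $\Mod(S)[\theta]$.
\end{enumerate}
\end{proposition}
\begin{proof}
First let $r=0$. Ten curves meeting in the pattern of the tree $E_{10}$ have a regular neighborhood of genus $5$ with one boundary component. By Lemma~\ref{lem:coords}(3), $S$ contains ten such curves that are admissible. Build $S$ from their neighborhood by attaching $1$-handles. Close up the core of each handle by a nonseparating arc in the preceding surface, chosen by Lemma~\ref{lem:coords}(3) to give an admissible curve. The curves obtained form a basis of $H_1(S;\Z)$. Theorem~\ref{thm:CS} now gives (1), and it gives (2) when $a$ is added to the list.

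Next we prove (3). Let $G\le\Mod(S)[\theta]$ be the group generated. By Lemma~\ref{lem:coords}(2), $G$ contains the twist about every nonseparating curve of $\xi$-winding number $\pm r$. By conjugation, the same holds with $f^*\xi$ in place of $\xi$, for any $f\in G$. Let $x$ be $\xi$-admissible. Then $(f^*\xi)(x)$ is even. By the construction in Lemma~\ref{lem:BP}, $x$ is homologous to nonseparating curves of $f^*\xi$-winding numbers $r$ and $-r$. So \eqref{eq:delta} shows that $\delta_\xi(G)$ is invariant under translation by $\pm r[x]$. Such $x$ generate $H_1(S;\Z)$, so $\delta_\xi(G)=rH_1(S;\Z)$. This contains $\delta_\xi(\Mod(S)[\theta])$, and (3) follows.

Finally, (1) and (2) for $r>0$ follow from (3) and the case $r=0$. For (2), use a lift $\xi$ on $S^+$ with $\xi(a)=0$, and take $c\subset S$.
\end{proof}

\section{Spin structures on non-orientable surfaces}\label{s:nonor}

In Sections~\ref{s:nonor}--\ref{s:subgroup} we fix integers $h\ge7$ and $k\ge3$ and a closed non-orientable surface $N$ with $n=2h+k$ crosscaps. Let $C$ be its oriented double cover, with deck transformation $\sigma$. For a two-sided curve $a$, we write $t_a$ for the Dehn twist about $a$ in either direction. The twist about the boundary of a M\"obius band is trivial. The group $\Tw(N)$ has index two and contains no crosscap slide \cite{Li}. We use the same notation for a group of mapping classes of a subsurface and for its image in $\Mod(N)$.

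Call a curve \emph{ordinary} if it is two-sided and its complement is connected and non-orientable. Equivalently, its class $v\in H_1(N;\Z/2)$ satisfies $v\cdot v=0$ and $v\ne0,w$, where $w$ is dual to $w_1(N)$. The ordinary curves form a single $\Mod(N)$-orbit. A nonseparating curve in an orientable subsurface is ordinary, since some two-sided curve meets it once.

\subsection{The structures}\label{ss:structures}
Fix an odd integer $s\ge1$ and put $r=2s$. We consider pairs $(q,\phi)$, where $q\colon H_1(N;\Z/2)\to\Z/4$ satisfies
\[
q(v+v')=q(v)+q(v')+2\,v\cdot v',
\]
and $\phi$ is an $s$-spin structure on $C$ with $\sigma^*\phi=-\phi$.

The form $q$ corresponds to a $\mathrm{Pin}^-$ structure on $N$ \cite[Section 3]{KT}. This pulls back to a $\sigma$-invariant $2$-spin structure on $C$. For it, a lift of a two-sided curve $a$ has even winding number exactly when $q(a)=2$. Combining this structure with $\phi$ by the Chinese remainder theorem, we obtain an $r$-spin structure $\theta$ on $C$ with
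\[
\sigma^*\theta=-\theta .
\]
An oriented subsurface of $N$ has a unique orientation-preserving lift to $C$, so it inherits an $r$-spin structure, again written $\theta$.

As in the introduction, a curve $a\subset N$ is \emph{admissible} if it is ordinary and $\theta(\tilde a)=0$ for a lift $\tilde a$. For ordinary $a$,
\begin{equation}\label{eq:admissible}
t_a\text{ preserves }q\text{ and }\phi\iff a\text{ is admissible}.
\end{equation}
Indeed, $t_a$ acts on $H_1(N;\Z/2)$ by the transvection along $[a]\neq0$, which preserves $q$ exactly when $q(a)=2$. It lifts to $(T_{\tilde a}T_{\sigma\tilde a}^{-1})^{\pm1}$, and some curve in $C$ meets $\tilde a$ once and misses $\sigma\tilde a$. So it preserves $\phi$ exactly when $\phi(\tilde a)=0$.

\subsection{Crosscap systems and bridges}

\begin{definition}
A \emph{crosscap system} is a set $m=\{m_1,\dots,m_k\}$ of disjoint one-sided curves with orientable complement. It gives a decomposition
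\[
N=F\cup M_1\cup\dots\cup M_k,
\]
where $M_i$ is a M\"obius band around $m_i$, and $F=F_m$ has genus $h$ and boundary components $\partial_i=\partial M_i$. For $i\ne j$, a \emph{bridge} between $M_i$ and $M_j$ is a curve that crosses each of $M_i,M_j$ in one essential arc, misses the other bands, and meets $F$ in two arcs whose union does not separate $F$.
\end{definition}

All crosscap systems are equivalent under $\Mod(N)$. We can now state the generation theorem.

\begin{maintheorem}\label{thm:C}
Let $m$ be a crosscap system, and let $\xi$ be a framing of $F$ that lifts $\theta$ and satisfies $\xi(\partial_1)=\pm s$. For $1\le i<k$, let $e_i$ be an admissible bridge between $M_i$ and $M_{i+1}$. Then
\[
\Tw(N)[q,\phi]=\pair{\Mod(F)[\xi],\,t_{e_1},\dots,t_{e_{k-1}}},
\]
and this group is transitive on admissible curves.
\end{maintheorem}

The proof uses the following orientable subsurfaces. A \emph{span} from $M_i$ to $M_j$, where $i\neq j$, is an arc that crosses $M_i$ essentially, runs through $F$ from $\partial_i$ to $\partial_j$, and then crosses $M_j$ essentially. The part running through $F$ is its \emph{middle arc}. Take one span, or two disjoint spans whose middle arcs together do not separate $F$. Let $F'$ be $F$ with a neighborhood of the middle arcs removed. It has genus at least $h-1\ge6$. Attach a thin $1$-handle to $F'$ along each span. The resulting \emph{span surface} $R\subset N$ is orientable, because each span crosses two M\"obius bands.

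A bridge is the same thing as a span closed up by a nonseparating arc of $F'$. It is nonseparating in $R$, and so it is ordinary. A bridge that meets $F$ in arcs $\alpha,\gamma$ contains two spans, with middle arcs $\alpha$ and $\gamma$. Thus it lies in two span surfaces, which we denote $R_\alpha$ and $R_\gamma$.

\subsection{Generators of $\Mod(N)$}\label{ss:generators}
Write $N$ as a sphere with crosscaps $\mu_1,\dots,\mu_n$. Let $a_i$ be the standard curve through $\mu_i,\mu_{i+1}$, so that $a_1,\dots,a_{n-1}$ is a chain. Let $b$ be the standard curve through $\mu_1,\dots,\mu_4$; it is a boundary component of a neighborhood of $a_1\cup a_2\cup a_3$. By Szepietowski's refinement \cite{Sz1} of Chillingworth's theorem, $\Mod(N)$ is generated by
\begin{equation}\label{eq:generators}
t_{a_1},\dots,t_{a_{n-1}},\quad t_b,\quad Y,
\end{equation}
where $Y$ is the slide of the crosscap $\mu_{n-1}$ along $a_{n-1}$. The slide $Y$ preserves $\mu_{n-1}$. It is the product of $t_{a_{n-1}}$ and the crosscap transposition exchanging $\mu_{n-1}$ and $\mu_n$ \cite[Section 2.2]{Sz2}.

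\begin{lemma}\label{lem:moves}
Any two crosscap systems are joined by a finite sequence of moves $m\mapsto t_e^{\pm1}(m)$, where $e$ is a bridge for $m$.
\end{lemma}
\begin{proof}
It suffices to show, for one $m$, that $\Mod(N)$ is generated by the stabilizer of $m$ and the twists about bridges for $m$.

In the disc containing $\mu_1,\dots,\mu_{2h+1}$, the complement of a neighborhood of $a_1\cup\dots\cup a_{2h}$ is a projective plane with two holes. The curve $a_{2h+1}$ meets it in two arcs joining the two boundary components. Cutting along one of them leaves a M\"obius band; let $m_1$ be its core. Then $m_1$ is homologous mod $2$ to $\mu_1+\dots+\mu_{2h+1}$, so the other arc is essential in the band and crosses $m_1$ once. Put $m_i=\mu_{2h+i}$ for $2\le i\le k$. This is a crosscap system $m$. It is preserved by $t_{a_1},\dots,t_{a_{2h}}$, by $t_b$, and, since $k\ge3$, by the crosscap transposition.

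Each remaining $a_i$ crosses two of the bands once each, so it lies in the surface $R$ of a single span. The cocore of the handle of $R$ joins two distinct boundary components. The standard generators of $\Mod(R)$ \cite[Corollary 4.16]{FM} can therefore be taken to be twists about nonseparating curves meeting the cocore at most once. Each such curve lies in $F$ or is a bridge.
\end{proof}

\section{Producing all admissible twists}\label{s:twists}

Let $\cA\le\Tw(N)[q,\phi]$ be the group generated by the twists about all admissible curves. For a crosscap system $m$, let $\cA_m$ be generated by $\Mod(F_m)[\theta]$ and the twists about admissible bridges for $m$. By Proposition~\ref{prop:gen}(1), $\cA_m\le\cA$. In this section we show that the generators in Theorem~\ref{thm:C} generate $\cA_m$, and that $\cA_m=\cA$. Throughout, $\Gamma$ is a subgroup of $\Mod(N)$.

\subsection{Comparing bridges}
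Let $e,e'$ be bridges between the same bands $M_i,M_j$. The essential arc of a M\"obius band is unique up to isotopy, and an isotopy can exchange its two ends. So we may position $e'$ to agree with $e$ near $M_i\cup M_j$, in such a way that its arcs $\alpha',\gamma'$ in $F$ have the same ends as the arcs $\alpha,\gamma$ of $e$. Orient all four arcs from $\partial_i$ to $\partial_j$. Given a framing $\xi$ of $F$, we call
\[
(p_1,p_2)=\bigl(\xi(\alpha'-\alpha),\ \xi(\gamma'-\gamma)\bigr)
\]
the \emph{displacement} of $e'$ from $e$. It depends on the chosen position of $e'$. By Lemma~\ref{lem:coords}, every displacement occurs, and bridges with equal displacements differ by an element of $\Mod(F)[\xi]$.

The lift of $e$ to $C$ that runs forward along $\alpha$ runs backward along $\sigma\gamma$. Since $\sigma^*\theta=-\theta$, it follows that if $\xi$ lifts $\theta$, then
\begin{equation}\label{eq:sum}
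\theta(\tilde e')-\theta(\tilde e)\equiv p_1+p_2\pmod r.
\end{equation}

\begin{lemma}[Transfer of winding number]\label{lem:transfer}
Suppose $\Gamma$ contains $\Mod(F)[\xi]$ and $t_e$. If the displacement of $e'$ from $e$ satisfies $p_1+p_2=0$, then $t_{e'}\in\Gamma$.
\end{lemma}
\begin{proof}
Displacements add, so it suffices to find one bridge with twist in $\Gamma$ for each of the displacements $\pm(1,-1)$.

Choose a nonseparating curve $c_2$ in $F\setminus(\alpha\cup\gamma)$. Join the two sides of a point of $\gamma$ to the two sides of a point of $c_2$ by disjoint arcs. This gives a curve $c_1$ that misses $\alpha$ and meets each of $\gamma,c_2$ once. By Lemma~\ref{lem:coords}(3) we can arrange first that $\xi(c_2)=0$ and then that $\xi(c_1)=0$. Let $F_-$ be a thin neighborhood of $\gamma\cup c_1\cup c_2$ in $F$, and let $F_+$ be the complement of a slightly larger neighborhood. Then $F_+$ is connected of genus $h-1$, and $\alpha$ is nonseparating in it.

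Attach three handles to $F_+$, along the rest of $e$, then along $c_1$, then along $c_2$. These curves are two-sided, so the result is an orientable subsurface $S\subset N$ containing $F_+$ and $F_-$. Orient $S$ to agree with $F$ on $F_+$. It then has the opposite orientation on $F_-$. Extend $\xi|_{F_+}$ to a framing $\xi^+$ of $S$ vanishing on $e,c_1,c_2$. By three applications of Proposition~\ref{prop:gen}(2),
\[
\Mod(S)[\xi^+]\le\Gamma .
\]
On $F_-$ we have $\xi^+=-\xi$, because these classes agree on the fiber and on the basis $c_1,c_2$ of $H_1(F_-)$.

Let $\gamma'\subset F_-$ be the band sum of $\gamma$ and $c_2$ along one half of $c_1$. The Euler characteristic formula for the resulting pair of pants gives $\xi(\gamma'-\gamma)=\pm1$. The two halves of $c_1$ leave $\gamma$ on opposite sides, so both signs occur. Choose a nonseparating arc $\alpha'\subset F_+$ with $\xi(\alpha'-\alpha)=-\xi(\gamma'-\gamma)$. These arcs define a bridge $e'$ that is nonseparating in $S$. As $e'$ runs backward along $\gamma'$,
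\[
\xi^+(e')=\xi^+(\alpha'-\alpha)-\xi^+(\gamma'-\gamma)=\xi(\alpha'-\alpha)+\xi(\gamma'-\gamma)=0 .
\]
Hence $t_{e'}\in\Mod(S)[\xi^+]\le\Gamma$.
\end{proof}

\begin{lemma}\label{lem:modr}
Suppose $\xi$ lifts $\theta$ and $\xi(\partial_1)=\pm s$. If $\Gamma$ contains $\Mod(F)[\xi]$ and the twist about a bridge $e$ between $M_1$ and $M_2$, then $\Gamma$ contains $\Mod(F)[\theta]$.
\end{lemma}
\begin{proof}
The twist about $\partial_1$ is trivial in $\Mod(N)$. Applied in the appropriate direction, it carries $e$ to an isotopic bridge $e''$ of displacement $(s,s)$. Let $e'$ be a bridge with $\gamma'=\gamma$ and displacement $(2s,0)$ from $e$. Its displacement from $e''$ is $(s,-s)$, so $t_{e'}\in\Gamma$ by Lemma~\ref{lem:transfer}.

Both $e$ and $e'$ lie in $R_\gamma$. Extend $\xi|_{F'}$ to a framing $\xi^+$ of $R_\gamma$ with $\xi^+(e)=0$. Then $\xi^+(e')=r$, and $\Mod(R_\gamma)[\xi^+]\le\Gamma$ by Proposition~\ref{prop:gen}(2). By Lemma~\ref{lem:coords}, this group carries $e'$ to a nonseparating curve $c\subset F'$ with $\xi(c)=r$. So $t_c\in\Gamma$, and Proposition~\ref{prop:gen}(3) applies.
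\end{proof}

\subsection{From a few bridges to all bridges}

\begin{lemma}\label{lem:span}
Let $R$ be a span surface. Suppose $\Gamma$ contains $\Mod(F)[\theta]$ and the twists about all admissible bridges containing one of the spans of $R$. Then $\Mod(R)[\theta]\le\Gamma$. In particular, $\Mod(R)[\theta]\le\cA_m$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:coords}(3), each span can be closed up to an admissible bridge by a nonseparating arc of $F'$. Apply Proposition~\ref{prop:gen}(2) to each handle.
\end{proof}

\begin{lemma}\label{lem:bridges}
Suppose $\Gamma$ contains $\Mod(F)[\theta]$ and, for each $i<k$, the twist about one admissible bridge between $M_i$ and $M_{i+1}$. Then $\cA_m\le\Gamma$.
\end{lemma}
\begin{proof}
Lift $\theta$ to a framing of $F$. Let $e,e'$ be admissible bridges between the same bands, with $t_e\in\Gamma$. By \eqref{eq:sum}, the displacement of $e'$ satisfies $p_1+p_2\equiv0\pmod r$. By Lemma~\ref{lem:coords}(2), $\Mod(F)[\theta]$ carries $e'$ to a bridge of displacement $(p_1,-p_1)$. So $t_{e'}\in\Gamma$ by Lemma~\ref{lem:transfer}. It therefore suffices to find one admissible bridge with twist in $\Gamma$ for each pair of bands.

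Suppose this is done for $M_i,M_j$ and for $M_j,M_l$, with $i\neq l$. Choose disjoint spans from $M_i$ to $M_j$ and from $M_l$ to $M_j$. Their span surface satisfies $\Mod(R)[\theta]\le\Gamma$ by Lemma~\ref{lem:span}. The spans cut $M_j$ into two rectangles, and one side of one rectangle joins the endpoints of the spans on $\partial_j$. Join the spans along this side. Join their other endpoints by a nonseparating arc of $F'$, chosen so that the resulting curve in $R$ is admissible. Its twist lies in $\Gamma$. Pushing the curve across the rectangle and off $M_j$ turns it into a bridge between $M_i$ and $M_l$.
\end{proof}

\subsection{Changing the crosscap system}

\begin{proposition}\label{prop:all}
For every crosscap system $m$ we have $\cA_m=\cA$. This group is transitive on admissible curves.
\end{proposition}
\begin{proof}
Let $e$ be a bridge for $m$, not necessarily admissible, with arcs $\alpha,\gamma$. Put $t=t_e^{\pm1}$. We check the hypotheses of Lemma~\ref{lem:bridges} for the system $t(m)$ and the group $\cA_m$. We use repeatedly that $t$ preserves any subsurface containing $e$ in its interior.

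Let $F'$ be $F$ cut along $\gamma$. Since $t(F')\subset R_\gamma$, Lemma~\ref{lem:span} gives $\Mod(t(F'))[\theta]\le\cA_m$. Choose a curve $c\subset F$ that crosses $\gamma$ once and misses $\alpha$. By Lemma~\ref{lem:coords}(3), applied to $t^*\theta$ on $F\setminus(\alpha\cup\gamma)$, we may assume that $t(c)$ is admissible. The curve $t(c)$ lies in $R_\alpha$, where it is nonseparating because it meets $e$ once. So its twist lies in $\cA_m$. Now $t(F)$ is $t(F')$ with one handle attached, and $t(c)$ runs once over that handle. Proposition~\ref{prop:gen}(2) gives $\Mod(t(F))[\theta]\le\cA_m$.

Next fix $i\ne j$. Choose a span from $M_i$ to $M_j$ that is disjoint from $e$ and whose middle arc does not separate $F\setminus(\alpha\cup\gamma)$. Together with the span of $e$ through $\gamma$, it defines a span surface $R$ containing $e$. Close up the new span to a bridge $e'$ that is nonseparating in $R$. By Lemma~\ref{lem:coords}(3) we may assume that $t(e')$ is admissible. Then $t(e')$ is an admissible bridge for $t(m)$ between the $i$th and $j$th bands. It is nonseparating in $R$, so its twist lies in $\cA_m$.

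Thus $\cA_{t(m)}\le\cA_m$. By Lemma~\ref{lem:moves}, $\cA_m$ does not depend on $m$. Every ordinary curve is a nonseparating curve of some $F_m$, so $\cA_m=\cA$.

Finally, by Lemma~\ref{lem:coords}(2), the admissible nonseparating curves of $F_m$ lie in one $\cA$-orbit. The surfaces $F$ and $t(F)$ have such a curve in common, inside $F\setminus(\alpha\cup\gamma)$. So this orbit is independent of $m$ as well, and it contains all admissible curves.
\end{proof}

\section{The admissible subgroup}\label{s:subgroup}

We now prove that $\cA=\Tw(N)[q,\phi]$. Let $\cA_q$ be generated by the twists about ordinary curves $a$ with $q(a)=2$. It is a normal subgroup of the stabilizer $\Mod(N)[q]$. We show first that $\cA$ is the stabilizer of $\phi$ in $\cA_q$, and then that $\cA_q=\Tw(N)[q]$.

\subsection{The odd part}
Consider all connected orientable subsurfaces $W\subset N$ of genus at least $6$, and all $f\in B(W)$ with $\delta(f)\equiv0\pmod s$. Let $K$ be the normal subgroup of $\Mod(N)$ that these elements generate. Since $\delta(f)$ is also even, each such $f$ lies in $\Mod(W)[\theta]$. Hence $K\le\cA$ by Proposition~\ref{prop:gen}(1).

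As $s$ is odd, $\delta$ maps $B(W)$ onto $H_1(W;\Z/s)$. So we obtain homomorphisms
\[
\beta_W\colon H_1(W;\Z/s)\to\Mod(N)/K,\qquad \delta(f)\mapsto fK .
\]
They are compatible with inclusions of subsurfaces, and the image of $\beta_W$ is $KB(W)/K$.

\begin{lemma}\label{lem:independent}
The group $KB(F_m)$ does not depend on $m$.
\end{lemma}
\begin{proof}
Let $R$ be the surface of a single span from $M_i$ to $M_j$. We claim that $\beta_R$ and $\beta_{F'}$ have the same image. The handle splits one boundary component of $F'$ into two boundary components $b',b''$ of $R$, which we give the boundary orientation. Thus $H_1(R)$ is generated by $H_1(F')$ and $[b']$, and $[b']+[b'']\in H_1(F')$.

The closure of $(F\cup M_i\cup M_j)\setminus R$ consists of the two bands cut open along the span, joined by the two strips beside the middle arc. It is an annulus $A$ with boundary $b'\cup b''$. Since $R\cup A$ is non-orientable, $b'$ and $b''$ are isotopic across $A$ as oriented curves.

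Choose disjoint connected subsurfaces $U',U''\subset R$ of genus $3$, with $b'\subset\partial U'$ and $b''\subset\partial U''$. Choose $f'\in B(U')$ and $f''\in B(U'')$ with $\delta(f')=2[b']$ and $\delta(f'')=2[b'']$. The surface $W=U'\cup A\cup U''$ is orientable of genus $6$, and $[b']=[b'']$ in $H_1(W)$. So $f'f''^{-1}\in K$. This says that $\beta_R(2[b'])=\beta_R(2[b''])$. As $s$ is odd, $\beta_R$ takes the same value on $[b']$ and on $\frac12([b']+[b''])$, which proves the claim.

Now let $e$ be a bridge with arcs $\alpha,\gamma$, and let $t=t_e^{\pm1}$. The group $H_1(t(F))$ is generated by the homology of $t(F\setminus\gamma)\subset R_\gamma$ and that of $t(F\setminus\alpha)\subset R_\alpha$. By the claim, the image of $\beta_{t(F)}$ lies in the image of $\beta_F$. Lemma~\ref{lem:moves} completes the proof.
\end{proof}

\begin{proposition}\label{prop:odd}
We have $\cA_q\subset\cA\cdot B(F)$. Every element of $\cA_q$ that preserves $\phi$ lies in $\cA$.
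\end{proposition}
\begin{proof}
Since $K\le\cA$, the set $P=\cA\cdot B(F_m)$ does not depend on $m$. Let $a$ be ordinary with $q(a)=2$, and choose $m$ with $a\subset F=F_m$. For $f\in B(F)$, the class $\delta_\theta(ft_a^{\pm1})$ is even by \eqref{eq:delta}. So it equals $\delta_\theta(f')$ for some $f'\in B(F)$, and
\[
ft_a^{\pm1}\in\Mod(F)[\theta]\,f'\subset P.
\]
Hence $Pt_a^{\pm1}\subset P$ for all such $a$, and $\cA_q\subset P$.

It remains to show that an element $f\in B(F)$ preserving $\phi$ lies in $\cA$. Regard $F$ as a subsurface of $C$, and let $x$ be a proper arc in $F$. Join $x$ to the reverse of $\sigma x$ through the annuli covering the M\"obius bands. This gives a closed immersed curve in $C$. The lift of $f$ changes its $\phi$-winding number by $2\pair{x,\delta(f)}$, since $\sigma^*\phi=-\phi$. So $\delta(f)\equiv0\pmod s$, and $f\in K\le\cA$.
\end{proof}

\subsection{The even part}\label{ss:two}
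We need three known results.
\begin{enumerate}
\item[(i)] The isometry group of a form $q$ as in Section~\ref{ss:structures} is generated by the transvections along classes $v$ with $q(v)=2$, provided $n\ge9$ (Nowik \cite[Theorem 3.2]{No}).
\item[(ii)] The kernel of the action of $\Mod(N)$ on $H_1(N;\Z/2)$ is generated by crosscap slides (Szepietowski \cite{Sz2}).
\item[(iii)] Let $N_\mu$ be obtained by collapsing a one-sided curve $\mu$ to a base point. Pushing the crosscap around loops defines a homomorphism $\pi_1(N_\mu)\to\Mod(N)$ whose image lies in the kernel in (ii). The slides of $\mu$ are the images of the one-sided simple loops. The image of a two-sided simple loop is a product of twists about the two boundary curves of its neighborhood \cite[Section 2.3]{Sz2}.
\end{enumerate}

\begin{proposition}\label{prop:two}
$\cA_q=\Tw(N)[q]$.
\end{proposition}
\begin{proof}
\emph{Step 1: an element $f\in\Mod(F_m)$ that preserves $q$ lies in $\cA_q$.} Let $\bar\theta$ be the reduction of $\theta$ mod $2$. The class $\delta_{\bar\theta}(f)$ pairs to zero with all closed curves, so it is a sum of boundary classes $[\partial_i]$. As $\partial_i$ is null-homologous mod $2$ in $N$, we have $q(\partial_i)=0$, and hence $\delta_{\bar\theta}(T_{\partial_i})=[\partial_i]$. These boundary twists are trivial in $\Mod(N)$. Multiplying by some of them puts $f$ in $\Mod(F_m)[\bar\theta]$, which lies in $\cA_q$ by Proposition~\ref{prop:gen}(1). In particular, $t_a^2\in\cA_q$ for every ordinary $a$.

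\emph{Step 2: $\cA_q$ surjects onto the isometry group of $q$.} A class $v\ne w$ with $q(v)=2$ is represented by an ordinary curve. By (i), it remains to treat the transvection along $w$ when $q(w)=2$. Choose a three-dimensional subspace $E\subset H_1(N;\Z/2)$ on which $q$ vanishes; one exists in any orientable subsurface of genus $4$ with one boundary component. The eight classes $v\in w+E$ are pairwise orthogonal and satisfy $q(v)=2$. The product of their transvections is $x\mapsto x+\sum_v(x\cdot v)v$. This is the identity, since a polynomial of degree at most two sums to zero over $\mathbb F_2^3$. So the transvection along $w$ is the product of the other seven.

\emph{Step 3: all crosscap slides have the same image in $G=\Mod(N)[q]/\cA_q$, of order at most two.} Let $\mu$ be a one-sided curve with non-orientable complement; only such curves have slides. Write
\[
\pi_1(N_\mu)=\pair{x_1,\dots,x_{n-1}\mid x_1^2\cdots x_{n-1}^2}.
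\]
For $i<j$, the class $x_ix_j$ is represented by a two-sided simple loop with connected non-orientable complement. By the classification of surfaces, its neighborhood is disjoint from $m_2,\dots,m_k$ for some crosscap system with $m_1=\mu$. By (iii) and Step 1, $x_ix_j$ maps to the identity in $G$. These elements normally generate the subgroup of orientation-preserving loops. Hence all slides of $\mu$ have one image $y_\mu\in G$, and $y_\mu^2=1$.

Let $a$ be an ordinary curve meeting $\mu$ once, and let $Y$ be the slide of $\mu$ along $a$. Then $Yt_aY^{-1}=t_a^{-1}$ \cite[Section 2.2]{Sz2}. So the slide $t_aYt_a^{-1}$ of $t_a(\mu)$ equals $t_a^2Y$, and Step 1 gives $y_{t_a(\mu)}=y_\mu$. Each generator in \eqref{eq:generators} either preserves $\mu_{n-1}$ or is the twist about an ordinary curve meeting $\mu_{n-1}$ once. It follows that $y_\mu$ is constant on the $\Mod(N)$-orbit of $\mu_{n-1}$. This orbit contains every $\mu$ under consideration.

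By Step 2 and (ii), $G$ is generated by crosscap slides. By Step 3, it has order at most two. Since $\cA_q\le\Tw(N)[q]\ne\Mod(N)[q]$, the proposition follows.
\end{proof}

\subsection{Proving Theorem~\ref{thm:C}}
\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\Gamma$ be generated by $\Mod(F)[\xi]$ and the $t_{e_i}$. Then $\Gamma\le\cA_m$, and Lemmas~\ref{lem:modr} and~\ref{lem:bridges} give equality. By Proposition~\ref{prop:all}, $\Gamma=\cA$, and this group is transitive on admissible curves. By Propositions~\ref{prop:odd} and~\ref{prop:two}, $\cA=\Tw(N)[q,\phi]$.
\end{proof}

\section{Construction of monodromy elements}\label{s:geometry}

We return to plane curves, of degree $d\ge7$. Complex forms of degree $d$ realize arbitrary $3$-jets at any two points and arbitrary $1$-jets at any four points. By averaging with the conjugate form, real forms realize arbitrary $3$-jets at one non-real point, and arbitrary $1$-jets at two non-real points that are not conjugate. In particular, the real forms with a non-real singular point have real codimension at least two. Positive forms make up a convex open set. The monic forms with $d$ distinct real roots over every real $(x,y)\neq(0,0)$ make up a connected open set \cite{Nu}. Neither kind has real singular points, so $\cP_d$ and $\cH_d$ are connected.

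\subsection{The invariants}
Let $f\in\cP_d$. The structure $\phi$ can be written down directly. Lift a loop in $UTC_f$ to a loop of points $\zeta\in\C^3\setminus\{0\}$ with tangent vectors $\dot\zeta$ to the cone $f=0$. Then $\zeta\times\dot\zeta=\kappa\,\nabla f(\zeta)$ for a loop $\kappa$ in $\C^*$. Multiplying the lift by a loop $\rho$ in $\C^*$ multiplies $\kappa$ by $\rho^{3-d}$. The degree of $\kappa$ mod $d-3$ is therefore well defined, and it is the value of $\phi$. This description shows that $\phi$ is locally constant in $f$ and that $\sigma^*\phi=-\phi$.

The surface $N_f$ misses the image of $\mathbb{RP}^2$ in $\CP^2/\sigma\cong S^4$ \cite{Ku}. It is smoothly embedded, and it moves by an isotopy as $f$ varies. So its Guillou--Marin form $q$ (see \cite{GM} or \cite[Section 2]{Hi}) is locally constant too. Thus $(q,\phi)$ is a pair as in Section~\ref{ss:structures}, with $s=d-3$.

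\begin{lemma}\label{lem:upper}
The group $\Gamma_d$ is generated by the twists about vanishing cycles, and every vanishing cycle is admissible. In particular, $\Gamma_d\le\Tw(N)[q,\phi]$.
\end{lemma}
\begin{proof}
By the remarks on jets, the positive forms whose only singularities are two conjugate nodes make up a submanifold of codimension two. The other singular positive forms have codimension at least four. Since the set of all positive forms is convex, $\pi_1(\cP_d)$ is generated by meridians of the submanifold. By the Picard--Lefschetz formula at the two nodes, a meridian acts on $N$ as the twist about the corresponding vanishing cycle $a$.

A plane curve of degree $d\ge4$ whose only singularities are two nodes is irreducible. So the preimage of $N\setminus a$ in $C$ is connected, and $a$ is ordinary. As $t_a$ preserves $q$ and $\phi$, the curve $a$ is admissible by \eqref{eq:admissible}.
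\end{proof}

\subsection{Concentric circles}\label{ss:circles}
Put $u=x+iy$ and $v=x-iy$. In the coordinates $(u,v,z)$, a form is real when $f=f^*$, where $f^*(u,v,z)=\overline{f(\bar v,\bar u,\bar z)}$. Consider the projection $(u:v:z)\mapsto v/u$. The unit circle corresponds to real values of $(x:y)$, and $\sigma$ covers the reflection in this circle.

Let $\cW$ be the open set of real forms such that $f(1,v,\cdot)$ has $d$ distinct roots whenever $|v|=1$. For $f\in\cW$ with $C_f$ smooth, let $F_f\subset C_f$ be the preimage of the closed unit disc. Then $C_f=F_f\cup\sigma F_f$, and the pairs $(C_f,F_f)$ form a bundle. Let $\xi$ be the framing of $F_f$ by the Hamiltonian vector field of $f(1,v,z)$.

Write $d=2k+\epsilon$ with $\epsilon\in\{0,1\}$, and put
\[
f_0=z^\epsilon\prod_{i=1}^k(z^2+c_i\,uv)\in\cW .
\]
In the \emph{positive case} we take $\epsilon=0$ and $0<c_1<\dots<c_k$. In the \emph{hyperbolic case} we take the $c_i$ distinct and negative. The polynomial $G(v,z)=f_0(1,v,z)$ is weighted homogeneous of degree $d$ for the weights $(2,1)$. It has an isolated singularity of multiplicity $k+\epsilon\ge4$ at the origin.

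We use the following theorem of Portilla Cuadrado--Salter \cite[Theorem A]{PS}. If an isolated plane curve singularity is not of type $A_n$ or $D_n$ and its Milnor fiber has genus at least $5$, then its geometric monodromy group is the framed mapping class group of the Hamiltonian framing.

\begin{lemma}\label{lem:milnor}
Every neighborhood of $f_0$ in the space of real forms monic in $z$ contains a form $f$, with $C_f$ smooth, with the following property. The surface $F=F_f$ is a Milnor fiber of $G$ with collars attached, and loops of smooth curves in the neighborhood realize all of $\Mod(F)[\xi]$. These loops lie in a disc of forms over which the collars form a trivial bundle.
\end{lemma}
\begin{proof}
Choose $a,b\in\C$ so that $G+av+bz$ is a Morse function with distinct critical values, and let $\Delta\subset\C$ be a large closed disc containing these values. Fix a large $\rho$. By weighted homogeneity, the curves
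\begin{equation}\label{eq:morse}
\{G+av+bz=t,\ |v|\le\rho\},\qquad t\in\Delta,
\end{equation}
are the fibers of a Morsification of $G$. So finitely many loops of regular values $t$ generate its geometric monodromy group \cite[Chapter 3]{AGV}.

For small $\lambda>0$, put
\[
p_t=u^{d-1}\bigl(a\lambda^{d-2}v+b\lambda^{d-1}z-t\lambda^du\bigr),\qquad f_{t,\lambda}=f_0+p_t+p_t^* .
\]
These forms are real and tend to $f_0$ as $\lambda\to0$. After rescaling,
\[
\lambda^{-d}f_{t,\lambda}(1,\lambda^2v,\lambda z)=G+av+bz-t+v^{d-1}\bigl(\bar a\lambda^{2d-4}+\bar b\lambda^{2d-2}z-\bar t\lambda^{2d}v\bigr),
\]
and the unit disc becomes $|v|\le\lambda^{-2}$.

Over $|v|\le\rho$, the rescaled curves converge to \eqref{eq:morse}. Over $\rho\le|v|\le\lambda^{-2}$, substitute $z=|v|^{1/2}\zeta$ and divide by $|v|^{d/2}$. The resulting polynomial in $\zeta$ differs from $G(v/|v|,\zeta)$ by $O(\rho^{1-d/2})+O(\lambda^{d-2})$ in each coefficient, uniformly for $t\in\Delta$. For $\rho$ large and $\lambda$ small it has simple roots. Hence this part of the curve is an unramified cover of an annulus, and it forms a trivial bundle of collars over $\Delta$.

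Along our finitely many loops, and for small $\lambda$, the curves are therefore smooth over the unit disc, and so everywhere by symmetry. Their halves form the bundle \eqref{eq:morse} with collars attached.

The surface $F$ has Euler characteristic $1-g$ and $k+\epsilon$ boundary components. Its genus is thus $(k-1)(k-1+\epsilon)\ge6$. Singularities of types $A_n$ and $D_n$ have multiplicity at most $3$. So the theorem quoted above applies.
\end{proof}

For the rest of this section we are in the positive case, and we take the form $f$ of Lemma~\ref{lem:milnor} as base point. The $i$th conic of $f_0$ contains a single circle over $|v|=1$, on which $\sigma$ acts freely. The corresponding circles in $C$ project to a crosscap system $m_1,\dots,m_k$ in $N$, whose complement is the interior of $F$. Here $h=(k-1)^2$. The collars become the M\"obius bands, so Lemma~\ref{lem:milnor} gives
\begin{equation}\label{eq:core}
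\Mod(F)[\xi]\le\Gamma_d .
\end{equation}

We can compute $\xi(\partial_i)$ on the circle $z=e^{i\tau}$, $v=-c_iz^2$ of the curve $G=0$. The $z$-component of its tangent vector has degree $1$. The $z$-component $-\partial_vG$ of the Hamiltonian field is a nonzero multiple of $z^{2k-2}$. Hence
\begin{equation}\label{eq:boundary}
\xi(\partial_i)=1-(2k-2)=-(d-3).
\end{equation}

\subsection{Bridges from tacnodes}

\begin{lemma}\label{lem:tacnode}
For each $i<k$, the group $\Gamma_d$ contains the twist about a bridge between $M_i$ and $M_{i+1}$.
\end{lemma}
\begin{proof}
Let $Q=z^2+c_i(x^2+y^2)$ and $c=c_{i+1}-c_i$. For $\tau\in[0,1]$, let $f^\tau$ be obtained from $f_0$ by replacing its $(i+1)$st factor with
\[
Q_\tau=Q+c(\tau x^2+y^2).
\]
These forms are positive, and $f^1=f_0$. For a real unit vector $(x,y)$, the number $c_i+c(\tau x^2+y^2)$ lies in $(c_i,c_{i+1}]$ unless $\tau=y=0$. So $f^\tau\in\cW$ for $\tau>0$. The only multiple roots of $f^0$ over the unit circle are the two conjugate points $p,\sigma p$ given by $y=Q=0$. They are tacnodes, where $Q$ and $Q_0$ are tangent.

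\emph{The local double cover.} Work near $p$ in the chart $x=1$. The projection is given by the coordinate $y$, and the unit circle becomes the real axis. By Weierstrass preparation, a form $f$ near $f^0$ is a unit times $Z^2-\Delta_f(y)$, where $Z=z-z_f(y)$. Since $\Delta_{f^0}$ vanishes to order four, $\Delta_f$ is a unit times a monic quartic $D_f(y)$ close to $y^4$.

The map $f\mapsto D_f$ from real forms to $\C^4$ is a submersion at $f^0$. Indeed, up to a unit, its derivative in the direction $\dot f$ is the restriction of $\dot f$ to $Z=0$, taken mod $y^4$, and real forms realize all $3$-jets at $p$. So $f^0$ has a neighborhood $V\times V'$ consisting of positive forms, on which $f\mapsto D_f$ is the first projection. Here $V$ is the set of monic quartics with all roots in a small disc about $0$, and $V'$ is a ball.

Let $V_0\subset V$ be the contractible set of quartics with two roots in each of the open upper and lower half-planes. If the neighborhood is small, then $V_0\times V'\subset\cW$. For small $\tau>0$, the quartic of $f^\tau$ has double roots at $\pm\sqrt{-\tau}$, so $f^\tau\in V_0\times V'$. Hence any smooth form in $V_0\times V'$ is joined to the base point by a path of positive forms in $\cW$ following the $f^\tau$. A small perturbation puts this path in $\cP_d$. Parallel transport along it respects the crosscap systems, and the two local sheets over the real axis correspond to $m_i$ and $m_{i+1}$.

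\emph{Removing the other singular points.} The linear system of forms $QQ_0A+y^4A'$, with $A,A'$ of degree $d-4$, contains $f^0$. Its base locus is $\{p,\sigma p\}$, and its real members are Zariski dense. By Bertini's theorem, it has a real member $f'\in V\times V'$, as close to $f^0$ as we like, that is singular only at $p$ and $\sigma p$. Near $p$ this form is a unit times
\[
(Q+\tfrac c2y^2)^2-\bigl(\tfrac{c^2}4-A'/A\bigr)y^4,
\]
where $A'/A$ is small. So $D_{f'}=y^4$. For $f$ near $f'$, the curve $C_f$ is smooth whenever $D_f$ has distinct roots, and the family of curves is trivial away from $p$ and $\sigma p$.

\emph{The twist.} Take $f$ near $f'$ such that $D_f$ has four distinct purely imaginary roots, two on each side of $0$. The three segments between consecutive roots lift to a chain of three curves in the local double cover. This cover embeds in $N_f$; call the images of the curves $e^-,e,e^+$. Exchanging the two middle roots by a half twist gives a loop in $\cP_d$ with monodromy $t_e$.

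The middle segment crosses the real axis once. So $e$ crosses each of $m_i,m_{i+1}$ once and misses the other $m_j$. The curves $e^\pm$ miss all the $m_j$, so they lie in $F$. Each arc of $e\cap F$ contains one of the two middle ramification points. It is therefore crossed once by one of $e^\pm$ and missed by the other. Hence the two arcs together do not separate $F$, and $e$ is a bridge.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $d=2k\ge8$. Then $k\ge4$ and $h=(k-1)^2\ge9$, so Sections~\ref{s:nonor}--\ref{s:subgroup} apply with $s=d-3$. By Lemma~\ref{lem:upper}, $\Gamma_d\le\Tw(N)[q,\phi]$.

By \eqref{eq:core}, $\Gamma_d$ contains the twist about every $\xi$-admissible curve of $F$. So $\theta$ vanishes on these curves, by \eqref{eq:admissible}. They include a basis of $H_1(F;\Z)$ by Proposition~\ref{prop:gen}(1), and hence $\xi$ lifts $\theta$. By \eqref{eq:boundary}, $\xi(\partial_1)=-s$. Lemma~\ref{lem:tacnode} gives bridges $e_i$ between consecutive bands with $t_{e_i}\in\Gamma_d$. They are admissible, again by \eqref{eq:admissible}. Theorem~\ref{thm:C} now gives
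\[
\Tw(N)[q,\phi]=\pair{\Mod(F)[\xi],\,t_{e_1},\dots,t_{e_{k-1}}}\le\Gamma_d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have $\cH_d\subset\cW$. Let $z_1(\vartheta)<\dots<z_d(\vartheta)$ be the roots of $f$ over $(x,y)=(\cos\vartheta,\sin\vartheta)$. The boundary of $F_f$ is parametrized by the pairs $(\vartheta,j)$, with $(\vartheta,j)$ identified with $(\vartheta+\pi,d+1-j)$. This parametrization is defined for all forms near $f_0$, including those with singular complex curves. So it agrees, up to homotopy, with the trivialization of the collars in Lemma~\ref{lem:milnor}. The hyperbolic case of that lemma shows that the monodromy group contains $\Mod(F)[\xi]$.

Conversely, the Hamiltonian field is nowhere zero on $F_f$ and varies continuously with $f$. At the boundary point $(\vartheta,j)$, its $v$-component is $e^{-i(d-1)\vartheta}$ times the value of $\partial_zf$ at the real point $(\cos\vartheta,\sin\vartheta,z_j(\vartheta))$. That value is real, with sign $(-1)^{d-j}$. The tangent vector to the boundary has $v$-component $-2ie^{-2i\vartheta}$. So the angle between the field and the boundary does not depend on $f$. Every monodromy therefore preserves $\xi$ relative to $\partial F$, and lies in $\Mod(F)[\xi]$.
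\end{proof}

\begin{thebibliography}{AGV}

\bibitem[AGV]{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko, \emph{Singularities of differentiable maps, Volume II}, Birkh\"auser, 1988.

\bibitem[BS1]{BS1} I.~Banerjee and N.~Salter, \emph{Monodromy and vanishing cycles for complete intersection curves}, preprint.

\bibitem[BS2]{BS2} I.~Banerjee and N.~Salter, \emph{Monodromy and vanishing cycles for sufficiently ample linear systems on simply connected surfaces}, arXiv:2512.04018.

\bibitem[Be]{Be} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[CS]{CS} A.~Calderon and N.~Salter, \emph{Framed mapping class groups and the monodromy of strata of Abelian differentials}, J. Eur. Math. Soc. 25 (2023); arXiv:2002.02472.

\bibitem[CL]{CL} R.~Cr\'etois and L.~Lang, \emph{The vanishing cycles of curves in toric surfaces I}, Compos. Math. 154 (2018).

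\bibitem[DK]{DK} A.~Degtyarev and V.~Kharlamov, \emph{Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, Russian Math. Surveys 55 (2000).

\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[GP]{GP} S.~Gadgil and D.~Pancholi, \emph{Homeomorphisms and the homology of non-orientable surfaces}, Proc. Indian Acad. Sci. Math. Sci. 115 (2005).

\bibitem[GM]{GM} L.~Guillou and A.~Marin, \emph{Une extension d'un th\'eor\`eme de Rohlin sur la signature}, C. R. Acad. Sci. Paris 285 (1977).

\bibitem[HR]{HR} G.~Heckman and S.~Rieken, \emph{Hyperbolic geometry and moduli of real curves of genus three}, Math. Ann. 370 (2018).

\bibitem[Hi]{Hi} S.~Hirose, \emph{On diffeomorphisms over non-orientable surfaces standardly embedded in the $4$-sphere}, Algebr. Geom. Topol. 12 (2012); arXiv:1109.1668.

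\bibitem[It]{It} I.~Itenberg, \emph{Groups of monodromy of non-singular curves of degree $6$}, in Real analytic and algebraic geometry (Trento, 1992), de Gruyter, 1995.

\bibitem[Jo]{Jo} D.~Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).

\bibitem[KT]{KT} R.~Kirby and L.~Taylor, \emph{Pin structures on low-dimensional manifolds}, in London Math. Soc. Lecture Note Ser. 151, Cambridge University Press, 1990.

\bibitem[Ku]{Ku} N.~Kuiper, \emph{The quotient space of $\CP(2)$ by complex conjugation is the $4$-sphere}, Math. Ann. 208 (1974).

\bibitem[Li]{Li} W.~B.~R. Lickorish, \emph{Homeomorphisms of non-orientable two-manifolds}, Proc. Cambridge Philos. Soc. 59 (1963); \emph{On the homeomorphisms of a non-orientable surface}, ibid. 61 (1965).

\bibitem[No]{No} T.~Nowik, \emph{Immersions of non-orientable surfaces}, Topology Appl. 154 (2007); arXiv:math/0310025.

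\bibitem[Nu]{Nu} W.~Nuij, \emph{A note on hyperbolic polynomials}, Math. Scand. 23 (1968).

\bibitem[PS]{PS} P.~Portilla Cuadrado and N.~Salter, \emph{Vanishing cycles, plane curve singularities, and framed mapping class groups}, Geom. Topol. 25 (2021); arXiv:2004.01208.

\bibitem[RW]{RW} O.~Randal-Williams, \emph{Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces}, J. Topol. 7 (2014).

\bibitem[Sa]{Sa} N.~Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. 216 (2019).

\bibitem[Sz1]{Sz1} B.~Szepietowski, \emph{The mapping class group of a nonorientable surface is generated by three elements and by four involutions}, Geom. Dedicata 117 (2006).

\bibitem[Sz2]{Sz2} B.~Szepietowski, \emph{Crosscap slides and the level $2$ mapping class group of a nonorientable surface}, Geom. Dedicata 160 (2012); arXiv:1006.5410.

\end{thebibliography}

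\end{document}
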